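\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}

\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbf{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mc}{\mathrm{mincut}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}

\title{An Exponential Lower Bound for Sketching Terminal Cuts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider sketches of a weighted graph $G$ with $k$ terminals that report, up to a factor of $1+\eps$, the minimum cut separating a given bipartition of the terminals. The corresponding spectral query has a sketch of size $\tilde O(k/\eps)$, however large $G$ is. It has been open whether size $\poly(k,1/\eps)$ is also possible for cuts. We show that it is not. Every sketch for undirected graphs needs $2^{\Omega(\min\{k,1/\eps\})}$ bits, even if it only has to answer one fixed query with constant probability. The same bound holds for the number of vertices in a $(1+\eps)$-cut sparsifier or flow sparsifier with arbitrary Steiner vertices. Two refinements are nearly tight. For $\eps=1/(5k^2)$ a sketch needs $\Omega(2^k/\sqrt k)$ bits, so one can hardly improve on listing all the answers. For every $\delta>0$ there are $n$-vertex graphs with $O(\log n)$ terminals that need $n^{1-\delta}$ bits for $\eps=1/\mathrm{polylog}(n)$, so one can hardly improve on sparsifying the whole graph. For directed graphs we show that $k^{\Omega(1/\eps)}$ bits are needed for fixed $\eps$. The proofs simulate catalytic branching programs by minimum cuts.
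\end{abstract}

\section{Introduction}

Let $G$ be a weighted graph on $n$ vertices with Laplacian $L$. A sketch of $G$ is a short string from which the energy $y^TLy$ of a query vector $y$ can be estimated up to a factor of $1+\eps$. The query is a \emph{cut} query if $y\in\{0,1\}^n$ and a \emph{spectral} query if $y\in\mathbb{R}^n$. A sketch may have to be correct on all queries at once (``for all''), or only on any one query with good probability (``for each'').

The dependence on $\eps$ is now understood up to logarithmic factors. In the for all model, the sparsifiers of Batson, Spielman and Srivastava \cite{BSS} have $O(n/\eps^2)$ edges, and $\Omega(n/\eps^2)$ bits are necessary \cite{AKW}. In the for each model, Andoni, Krauthgamer and Woodruff \cite{AKW} found the bound $\tilde\Theta(n/\eps)$ for cut queries. Chen, Qin, Woodruff and Zhang \cite{CQWZ} were the first to beat $\eps^{-2}$ for spectral queries, with $\tilde O(n/\eps^{1.6})$ bits, and Jambulapati and Sidford \cite{JS} reached $\tilde O(n/\eps)$. Cut sketches of this size can even be maintained in data streams \cite{DGL,LNSW}.

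All of these bounds are linear in $n$. Often, however, $G$ is one piece of a larger network and meets the rest only at $k\ll n$ \emph{terminals}. A query then fixes $y$ on the terminals, and the remaining coordinates take whichever values minimize the energy. One would like a sketch whose size depends on $k$ in place of $n$. Again there are two kinds of query:
\begin{enumerate}
\item $y$ is real, and the answer is the power dissipated by an electrical network with prescribed terminal potentials;
\item $y$ is Boolean, and the answer is the minimum cut separating two given sets of terminals.
\end{enumerate}

The first kind is easy. The answer is the quadratic form of the Schur complement of $L$, which is a Laplacian on $k$ vertices. Hence size $k/\eps$ suffices, up to logarithmic factors.

The second kind is the subject of vertex sparsification. There one asks for a small graph, called a \emph{cut sparsifier}, that preserves all terminal cuts. Exact sparsifiers with $2^{2^k}$ vertices exist \cite{HKNR}, and $2^{\Omega(k)}$ vertices are necessary \cite{KRi,KRa}. A graph on the terminals alone achieves approximation $O(\log k/\log\log k)$ \cite{Moi,LM}. For integer capacities, Chuzhoy \cite{Chu} and Kratsch and Wahlstr\"om \cite{KW} obtained sizes polynomial in the total capacity at the terminals, which is not bounded in terms of $k$.

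There was reason to hope that allowing a factor of $1+\eps$ makes the exponential cost disappear. It does so in the two best-studied families for which exact sparsifiers are exponentially large. Andoni, Gupta and Krauthgamer \cite{AGK} obtained size $\poly(k/\eps)$ for quasi-bipartite graphs, even for multicommodity flows. Chen and Tan \cite{CT} obtained size $\tilde O(k/\poly(\eps))$ for planar graphs. The question left by this line of work is whether \emph{every} graph has a $(1+\eps)$-cut sparsifier, or at least a sketch, of size $\poly(k,1/\eps)$. To our knowledge, the only superpolynomial lower bounds were for sparsifiers of a restricted form, such as the bound $k^{\tilde\Omega(1/\eps)}$ of \cite{CT} for sparsifiers obtained by contraction.

\medskip\noindent
{\bf Our Contributions.} We answer the question in the negative. Every $(1+\eps)$-sketch of the terminal cuts of undirected graphs needs
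\[
2^{\Omega(\min\{k,\,1/\eps\})}
\]
bits, even in the for each model. Cut sparsifiers and flow sparsifiers need this many vertices (Theorem~\ref{thm:basic}). In particular, the size is superpolynomial in $k$ as soon as $\eps=o(1/\log k)$. So although cut queries on the whole graph are a special case of spectral queries, cut queries on terminals are exponentially harder than spectral ones.

\medskip\noindent
{\it A $2^{\Omega(\min\{k,1/\eps\})}$ lower bound.}
We store an arbitrary function $f:\{0,1\}^m\to\{0,1\}$ in a graph with $O(m)$ terminals, so that $f(x)$ changes the answer to the query for $x$ by a factor of $1+\Omega(1/m)$.

The first ingredient is a switch. It is a star with four edges that behaves like an edge or like a non-edge, depending on which side of the cut a controlling terminal lies. With switches a graph can simulate a branching program, and one terminal can control any number of switches. But every switch adds a fixed cost to the cut, whether or not the computation passes through it. A branching program for a generic $f$ has about $2^m$ nodes, and a single computation path contributes only $1$ to the cut. The relative gap is then exponentially small.

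The second ingredient removes this waste. A \emph{catalytic} branching program \cite{GKM} has many start nodes and computes $f(x)$ along vertex-disjoint paths from all of them. Potechin \cite{Pot} showed that every $f$ has such a program with only $O(m)$ nodes per path; the idea is related to Razborov's bound on submodular complexity measures \cite{Raz}. Each path now pays for $O(m)$ switches and contributes $f(x)$ to the cut, which gives the gap we want. The programs are known. What is new here is their simulation by undirected cuts and the consequences for sketching.

\medskip\noindent
{\it An $\Omega(2^k/\sqrt k)$ and an $n^{1-\delta}$ lower bound.}
There are two trivial sketches: a table of all $2^{k-1}$ answers, and an edge sparsifier of the whole graph. Each of them is nearly optimal in some range. Using one terminal per input bit, we show that $\Omega(2^k/\sqrt k)$ bits are needed for $\eps=1/(5k^2)$ (Theorem~\ref{thm:table}).

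The graphs so far have doubly exponential size, which leaves room for a bound such as $\poly(k,1/\eps,\log n)$. To exclude this we use a program that evaluates a low-degree extension of $f$ along a line, following Cook and Mertz \cite{CM}. For every $\delta>0$ it gives $n$-vertex graphs with $O(\log n)$ terminals that need $n^{1-\delta}$ bits for $\eps=1/\mathrm{polylog}(n)$ (Theorem~\ref{thm:linear}). Hence no sketch has size $\poly(k,1/\eps)\cdot n^{1-\delta}$, while $\tilde O(n/\eps^2)$ is always possible.

\medskip\noindent
{\it Further bounds.}
The Appendix contains three complements. Directed graphs need $k^{\Omega(1/\eps)}$ bits, which rules out every bound of the form $g(\eps)\cdot\poly(k)$ (Theorem~\ref{thm:directed}). Sparsifiers obtained by contraction need a number of vertices that is doubly exponential in $\min\{k,1/\eps\}$ (Theorem~\ref{thm:contract}); a doubly exponential bound was known for exact contractions \cite{KPZ}. Finally, if the error may be $\eps$ times the total capacity, then our lower bound still holds and is matched up to a factor of $\log(1/\eps)$ in the exponent (Theorem~\ref{thm:additive}).

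We do not decide whether undirected graphs have sketches of size $\poly(k)$ for each \emph{fixed} $\eps$. Theorem~\ref{thm:additive} shows that a negative answer would have to use cuts that are a vanishing fraction of the total capacity.

\section{Preliminaries}

\paragraph{Notations and definitions.}
A graph $G=(V,E,c)$ has positive capacities $c_e$ and a set $T\subseteq V$ of $k$ terminals. Graphs are undirected except in Appendix~\ref{app:directed}, and logarithms are to base $2$. We describe a cut by a vector $y\in\{0,1\}^V$. For $S\subseteq T$ let
\[
\mc_G(S)=\min\Big\{\sum_{\{u,w\}\in E}c_{uw}|y_u-y_w| \;:\; y\in\{0,1\}^V,\ y=1\text{ on }S,\ y=0\text{ on }T\setminus S\Big\}.
\]

\begin{definition}[$(1+\eps)$-terminal-sketch]
A \emph{$(1+\eps)$-terminal-sketch} consists of a randomized map from graphs to bit strings and an estimator. For every $G$ and every $S\subseteq T$, the estimator, given the string and $S$, must output a number in $(1\pm\eps)\mc_G(S)$ with probability at least $2/3$. The two may share randomness, and their running time is unrestricted.
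\end{definition}

\begin{definition}[$(1+\eps)$-cut-sparsifier]
A graph $H$ containing $T$ is a \emph{$(1+\eps)$-cut-sparsifier} of $G$ if $\mc_G(S)\le\mc_H(S)\le(1+\eps)\mc_G(S)$ for all $S\subseteq T$. Its other vertices, its edges and its capacities are arbitrary.
\end{definition}

A \emph{flow sparsifier} preserves the set of routable multicommodity demands between terminals up to a factor of $1+\eps$. By the max-flow min-cut theorem, $\mc_G(S)$ is the largest total routable demand between $S$ and $T\setminus S$. So every flow sparsifier is a cut sparsifier, and our lower bounds apply to both.

We use two known results.

\begin{lemma}[Indexing, see \cite{KN}]\label{lem:index}
Suppose Alice has $f\in\{0,1\}^N$, Bob has $x\in[N]$, and they share randomness. If Alice sends one message from which Bob finds $f(x)$ with probability at least $2/3$, then the message has $\Omega(N)$ bits in the worst case.
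\end{lemma}

\begin{lemma}[\cite{BSS}]\label{lem:bss}
For $0<\eps<1$, every graph on $v$ vertices has a reweighted subgraph with $O(v/\eps^2)$ edges in which the capacity of every cut is between $1$ and $1+\eps$ times its original value.
\end{lemma}

All our bounds on sketches go through the following notion.

\begin{definition}[Hard family]
Let $X$ be a set of size $N$. An \emph{$(N,\eps)$-hard family} consists of a graph $G_f$ on a common terminal set for every $f:X\to\{0,1\}$, a query $S_x$ for every $x\in X$, and a number $U>0$, such that
\[
\mc_{G_f}(S_x)\le U\ \text{ if } f(x)=0,\qquad \mc_{G_f}(S_x)\ge(1+5\eps)U\ \text{ if } f(x)=1 .
\]
\end{definition}

\begin{lemma}\label{lem:hard}
Let $\eps\le1/5$ and consider an $(N,\eps)$-hard family.
\begin{enumerate}
\item Every $(1+\eps)$-terminal-sketch uses $\Omega(N)$ bits on some member.
\item For some member, every $(1+\eps)$-cut-sparsifier has $\Omega\big(\eps^2N/\log(N/\eps)\big)$ vertices.
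\end{enumerate}
\end{lemma}

\begin{proof}
Since $1+\eps<(1-\eps)(1+5\eps)$, a correct estimate of $\mc_{G_f}(S_x)$ determines $f(x)$. The first part follows from Lemma~\ref{lem:index}.

For the second part, suppose every $G_f$ has a sparsifier with at most $v\le N$ vertices. Apply Lemma~\ref{lem:bss} to it, leaving at most $M=O(v/\eps^2)$ edges. Lower every capacity above $2U$ to $2U$, and then round every capacity up to a multiple of $\eps U/M$. Call the result $H_f$. If $f(x)=0$, then
\[
\mc_{H_f}(S_x)\le\big((1+\eps)^2+\eps\big)U<(1+5\eps)U .
\]
If $f(x)=1$, then $\mc_{H_f}(S_x)\ge\min\{(1+5\eps)U,2U\}=(1+5\eps)U$. So $H_f$ determines $f$. Each capacity takes one of $O(M/\eps)$ values, so $H_f$ is described by $O(M\log(v/\eps))$ bits. Hence $N=O(v\eps^{-2}\log(N/\eps))$.
\end{proof}

\section{A Basic Lower Bound}

In this section we prove the bound $2^{\Omega(\min\{k,1/\eps\})}$. We first realize a special class of functions as terminal cuts, and then show that this class contains a multiple of every Boolean function.

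\subsection{Special Functions}

\begin{definition}[Permutation program]
A \emph{permutation program} on inputs $x\in\Z_q^m$ has a set $\mathcal{A}$ of $W$ \emph{states}, a labeling $\alpha:\mathcal{A}\to\{0,1\}$, and $\ell$ \emph{steps}. Step $j$ has an index $i_j\in[m]$ and a permutation $\pi_j^b$ of $\mathcal{A}$ for each $b\in\Z_q$. On input $x$, the \emph{trajectory} of a state $a$ is $a_0,\dots,a_\ell$, where $a_0=a$ and $a_j=\pi_j^{x_{i_j}}(a_{j-1})$. The \emph{value} of the program is
\[
\val(x)=\big|\{a\in\mathcal{A}:\alpha(a_0)\ne\alpha(a_\ell)\}\big| .
\]
\end{definition}

A permutation that does not depend on $x$ can be merged into a neighboring step, so we do not count it as a step. We take $q=2$ everywhere except in Appendix~\ref{app:directed}.

Algorithm~\ref{alg:network} turns a program into a graph. Every edge it adds has capacity $1$, and parallel edges are merged. The query for an input $x$ is
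\[
S_x=\{s\}\cup\{\tau_{i,x_i}:i\in[m]\}.
\]

\begin{algorithm}[t]
\KwIn{A permutation program $\mathcal{P}$ on $\{0,1\}^m$}
\KwOut{A graph with terminals $s$, $t$ and $\tau_{i,b}$ for $i\in[m]$, $b\in\{0,1\}$}
For $j=0,\dots,\ell$ create \emph{layer} $j$, with a vertex $(j,a)$ for each state $a$\;
\For{$j=1,\dots,\ell$}{
  \ForEach{state $a$ and $b\in\{0,1\}$}{
    Create a \emph{switch}: a new vertex joined to $(j-1,a)$, $(j,\pi_j^b(a))$, $t$ and $\tau_{i_j,b}$\;
  }
  Add an edge from $s$ to each vertex of layers $j-1$ and $j$\;
}
\ForEach{state $a$}{
  Join $(0,a)$ and $(\ell,a)$ to $s$ if $\alpha(a)=1$, and to $t$ otherwise\;
}
\caption{{\bf Network}($\mathcal{P}$)}
\label{alg:network}
\end{algorithm}

\begin{lemma}\label{lem:network}
The graph $G=\textbf{Network}(\mathcal{P})$ has $2m+2$ terminals, $(3\ell+1)W$ other vertices, capacities in $\{1,2\}$, and total capacity $(10\ell+2)W$. For every $x\in\{0,1\}^m$,
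\[
\mc_G(S_x)=3\ell W+\val(x).
\]
\end{lemma}

\begin{proof}
The counts are immediate. Fix $x$, which fixes $y$ on the terminals, and fix any values of $y$ on the layers. No two switches are adjacent, so each can be placed on its best side separately.

Consider a switch with neighbors $u,w,t,\tau$. Its four edges contribute the smaller of the number of ones and the number of zeros among $y_u,y_w,y_t,y_\tau$. Since $y_t=0$, this is
\[
\min\{y_u+y_w+y_\tau,\ 4-y_u-y_w-y_\tau\}=
\begin{cases}
y_u+y_w & \text{if } y_\tau=0,\\
1+|y_u-y_w| & \text{if } y_\tau=1.
\end{cases}
\]

Now consider step $j$. The $W$ switches with $b\ne x_{i_j}$ have $y_\tau=0$. As $\pi_j^b$ is a permutation, they contribute $y_u$ exactly once for each vertex $u$ of layers $j-1$ and $j$. The edges that this step adds at $s$ contribute $1-y_u$ for the same vertices. Together these two groups contribute $2W$, whatever $y$ is. The $W$ switches with $b=x_{i_j}$ have $y_\tau=1$, and they contribute $W+\sum_a|y_{(j-1,a_{j-1})}-y_{(j,a_j)}|$, where the sum is over all trajectories.

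We add up the steps and include the edges from the last loop of the algorithm. The cheapest cut with the given values on the layers has capacity
\begin{equation}\label{eq:cut}
3\ell W+\sum_{a\in\mathcal{A}}\Big(\big|\alpha(a_0)-y_{(0,a_0)}\big|+\sum_{j=1}^{\ell}\big|y_{(j-1,a_{j-1})}-y_{(j,a_j)}\big|+\big|y_{(\ell,a_\ell)}-\alpha(a_\ell)\big|\Big).
\end{equation}
Different trajectories use different vertices, so the terms of the outer sum can be minimized separately. The minimum of the term for $a$ is $|\alpha(a_0)-\alpha(a_\ell)|$.
\end{proof}

\subsection{General Functions}

By Lemma~\ref{lem:network}, we need a short program whose value is comparable to its number of states when $f(x)=1$. The number of states itself does not matter. The following is a form of Potechin's construction \cite{Pot}.

\begin{lemma}\label{lem:potechin}
For every $f:\Z_q^m\to\{0,1\}$ there is a permutation program with $\ell=2m$ steps and $W=2^{q^m}$ states such that $\val(x)=W\cdot f(x)$ for all $x$. It reads each coordinate of $x$ twice, and exactly half of its states have label $1$.
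\end{lemma}

\begin{proof}
The states are all tables $r:\Z_q^m\to\{0,1\}$, and $\alpha(r)=r(0)$. Let $e_i$ be the $i$th unit vector. The program has three stages.
\begin{enumerate}
\item For $i=1,\dots,m$, replace $r$ by the table $u\mapsto r(u-x_ie_i)$.
\item Replace $r$ by $r\oplus f$. This does not depend on $x$.
\item For $i=1,\dots,m$, replace $r$ by the table $u\mapsto r(u+x_ie_i)$.
\end{enumerate}
Each operation permutes the set of tables. Starting from $r$, the three stages produce the tables $r(u-x)$, then $r(u-x)\oplus f(u)$, and finally $r(u)\oplus f(u+x)$. So the final label is $r(0)\oplus f(x)$. It differs from the initial label for every $r$ if $f(x)=1$, and for no $r$ if $f(x)=0$.
\end{proof}

We can now prove our main result.

\begin{theorem}\label{thm:basic}
Let $k\ge4$ and $\eps\le1/30$, and put $m=\min\{\lfloor k/2\rfloor-1,\lfloor 1/(30\eps)\rfloor\}$. Every $(1+\eps)$-terminal-sketch for undirected graphs with $k$ terminals uses $\Omega(k\,2^m/m)$ bits. Moreover, there is such a graph for which every $(1+\eps)$-cut-sparsifier has $\Omega(2^m/m^3)$ vertices.
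\end{theorem}

\begin{proof}
For $f:\{0,1\}^m\to\{0,1\}$, let $G_f$ be the network of the program in Lemma~\ref{lem:potechin}. By Lemma~\ref{lem:network},
\begin{equation}\label{eq:basic}
\mc_{G_f}(S_x)=\big(6m+f(x)\big)W .
\end{equation}
These graphs have $2m+2\le k$ terminals, and we add isolated terminals to reach $k$. They form a $(2^m,\frac1{30m})$-hard family, and $\eps\le\frac1{30m}$. The bound on sparsifiers follows from Lemma~\ref{lem:hard}.

For sketches, take the disjoint union of $\lfloor k/(2m+2)\rfloor$ such networks, each with its own function. To query one of them, put the terminals of all the others outside $S$, so that they contribute nothing. This gives a $(\lfloor k/(2m+2)\rfloor2^m,\frac1{30m})$-hard family, and we apply Lemma~\ref{lem:hard} again.
\end{proof}

\section{Improved Lower Bounds}

The graphs of Theorem~\ref{thm:basic} are wasteful in two ways. They use two terminals for each input bit, and they have doubly exponentially many vertices. We remove each kind of waste in turn, at a polynomial cost in $\eps$.

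\subsection{Fewer Terminals}

If $x$ has equally many zeros and ones, then the negation of $x_i$ is the majority of the other bits. A single non-terminal vertex can compute this majority.

\begin{theorem}\label{thm:table}
Let $k\ge6$ and $\eps=1/(5k^2)$. Every $(1+\eps)$-terminal-sketch for undirected graphs with $k$ terminals uses $\Omega(2^k/\sqrt k)$ bits. Moreover, there is such a graph for which every $(1+\eps)$-cut-sparsifier has $2^k/\poly(k)$ vertices or more.
\end{theorem}

\begin{proof}
Let $m$ be the even number in $\{k-3,k-2\}$, and let $X$ be the set of $x\in\{0,1\}^m$ with exactly $m/2$ ones. Given $f:X\to\{0,1\}$, extend it by zero and take the graph $G_f$ of \eqref{eq:basic}. Make each $\tau_{i,0}$ a non-terminal, and join it to every $\tau_{j,1}$ with $j\ne i$ by an edge of capacity $2W$. There are now $m+2$ terminals, and we add an isolated one if necessary. The query for $x$ is $\{s\}\cup\{\tau_{i,1}:x_i=1\}$.

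Fix $x\in X$. Among the $m-1$ bits $x_j$ with $j\ne i$, exactly $m/2$ equal $1-x_i$. So the new edges at $\tau_{i,0}$ contribute $2W(m/2-1)$ if $y_{\tau_{i,0}}=1-x_i$, and $2W$ more otherwise. The old edges at $\tau_{i,0}$ have total capacity $2W$, because the program reads $x_i$ twice. Setting $y_{\tau_{i,0}}=1-x_i$ therefore never increases the capacity of a cut. Once this is done for all $i$, the vertices $\tau_{i,b}$ are placed as in the query $S_x$. By \eqref{eq:basic}, the minimum cut is
\[
\big(6m+f(x)\big)W+2Wm(m/2-1)=\big(m^2+4m+f(x)\big)W .
\]
As $m^2+4m<k^2$, the family is $\big(\binom m{m/2},\eps\big)$-hard. Now apply Lemma~\ref{lem:hard}.
\end{proof}

\subsection{Fewer Vertices}

The next program has only slightly more than $2^m$ states. It rests on the classical fact that a value of a low-degree polynomial can be recovered from its values on a line \cite{BF}. Cook and Mertz \cite{CM} used this fact to compute with registers whose initial contents are arbitrary, and our program is a variant of theirs.

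\begin{lemma}\label{lem:line}
Let $D,b\ge1$ be integers, let $m=Db$, and let $p>D2^b$ be a prime. For every $f:\{0,1\}^m\to\{0,1\}$ there is a permutation program with $\ell=pm$ steps and $W=p^{D+2}$ states such that $\val(x)=(1-1/p)W\cdot f(x)$ for all $x$.
\end{lemma}

\begin{proof}
Split $x$ into $D$ blocks of $b$ bits, and read block $i$ as the integer $\xi_i=\sum_{j=0}^{b-1}2^jx_{i,j}$. Put $\hat x=(1,\xi_1,\dots,\xi_D)\in\F_p^{D+1}$ and $\theta=(p-1)/2$.

By interpolation on the grid $\{0,\dots,2^b-1\}^D$, there is a polynomial over $\F_p$, of degree less than $2^b$ in each of $D$ variables, whose value at $(\xi_1,\dots,\xi_D)$ is $\theta f(x)$ for every $x$. Its total degree is at most $p-1$. Multiply each monomial by a suitable power of a new variable $r_0$. This gives a homogeneous polynomial $P(r_0,\dots,r_D)$ of degree $p-1$ with $P(\hat x)=\theta f(x)$.

Fix $r\in\F_p^{D+1}$. The polynomial $\lambda\mapsto P(r+\lambda\hat x)$ has degree at most $p-1$, and its coefficient of $\lambda^{p-1}$ is $P(\hat x)$. The sum $\sum_{\lambda\in\F_p}\lambda^j$ equals $0$ for $0\le j<p-1$ and $-1$ for $j=p-1$. Hence
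\begin{equation}\label{eq:line}
\sum_{\lambda\in\F_p}P(r+\lambda\hat x)=-\theta f(x).
\end{equation}

The states are the pairs $(r,z)\in\F_p^{D+1}\times\F_p$, and $\alpha(r,z)=1$ exactly when $z\in\{0,\dots,\theta-1\}$. The program repeats the following round $p$ times.
\begin{enumerate}
\item Replace $z$ by $z-P(r)$, and then $r_0$ by $r_0+1$. This does not depend on $x$.
\item For each of the $m$ bits $x_{i,j}$, replace $r_i$ by $r_i+2^jx_{i,j}$.
\end{enumerate}
Each operation permutes the states, and one round maps $(r,z)$ to $(r+\hat x,\,z-P(r))$. By \eqref{eq:line}, the whole program maps $(r,z)$ to $(r,\,z+\theta f(x))$. If $f(x)=0$, no label changes. If $f(x)=1$, the label changes for every $z$ other than $\theta$.
\end{proof}

We conclude with the bound in terms of the number of vertices.

\begin{theorem}\label{thm:linear}
For every $0<\delta<1$ and infinitely many $n$, there are $k\le2\log n+2$ and $\eps\ge(\log n)^{-O(1/\delta)}$ for which the following holds. Every $(1+\eps)$-terminal-sketch for undirected $n$-vertex graphs with $k$ terminals and capacities in $\{1,2\}$ uses at least $n^{1-\delta}$ bits. Moreover, there is such a graph for which every $(1+\eps)$-cut-sparsifier has at least $n^{1-\delta}$ vertices.
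\end{theorem}

\begin{proof}
Fix $\kappa=\lceil1/\delta\rceil$ and let $D\to\infty$. Put $b=\lceil\kappa\log D\rceil$ and $m=Db$, and choose a prime $p$ with $D2^b<p\le2D2^b$. Apply Lemma~\ref{lem:network} to the programs of Lemma~\ref{lem:line}. The minimum cut for $S_x$ is $3\ell W$ if $f(x)=0$, and at least $(3\ell+\frac12)W$ if $f(x)=1$. So we obtain a $(2^m,\eps)$-hard family with $\eps=1/(30pm)$.

Its graphs have $k=2m+2$ terminals and $n=(3pm+1)p^{D+2}+k$ vertices. Therefore
\[
m\le\log n\le(D+3)(b+\log D+1)+\log m+O(1)\le\Big(1+\frac1\kappa+o(1)\Big)m .
\]
This gives $k\le2\log n+2$ and $2^m\ge n^{1-1/(\kappa+1)-o(1)}$. Since $p\le4D^{\kappa+1}$ and $D\le m\le\log n$, we also have $1/\eps=O((\log n)^{\kappa+2})$. Both bounds of Lemma~\ref{lem:hard} are thus at least $2^m/\mathrm{polylog}(n)$. As $1/(\kappa+1)<\delta$, this exceeds $n^{1-\delta}$ for large $D$.
\end{proof}

These graphs have total capacity $O(n)$. So at this accuracy, a polynomial dependence on the total capacity at the terminals, as in \cite{KW}, cannot be avoided.

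\appendix
\section{Appendix}

\subsection{Lower Bound for Directed Graphs}\label{app:directed}

In a directed graph, an arc $u\to w$ contributes its capacity to a cut when $y_u=1$ and $y_w=0$. The first part of Lemma~\ref{lem:hard} holds unchanged. The gain is that a directed switch can cost nothing when it is off, so one step can read a symbol from a large alphabet.

\begin{theorem}\label{thm:directed}
Let $\eps\le1/20$ and $k\ge1/\eps$. Every $(1+\eps)$-terminal-sketch for directed graphs with $k$ terminals uses $\Omega\big((8\eps k)^{\lfloor1/(20\eps)\rfloor}\big)$ bits.
\end{theorem}

\begin{proof}
Put $m=\lfloor1/(20\eps)\rfloor$ and $q=\lfloor(k-2)/(2m)\rfloor$. Then $q\ge10\eps(k-2)-1\ge8\eps k$. For $f:\Z_q^m\to\{0,1\}$ take the program of Lemma~\ref{lem:potechin}.

The terminals are $s$, $t$ and $\tau^+_{i,b},\tau^-_{i,b}$ for $i\in[m]$ and $b\in\Z_q$, padded to $k$ by isolated ones. Create the layers as in Algorithm~\ref{alg:network}. For each step $j$, state $a$ and symbol $b$, write $u=(j-1,a)$ and $w=(j,\pi_j^b(a))$, and add two new vertices $A,B$ with the unit arcs
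\[
u\to A,\qquad A\to\tau^-_{i_j,b},\qquad \tau^+_{i_j,b}\to B,\qquad B\to A,\qquad B\to w .
\]
Finally, add the unit arc $s\to(0,a)$ if $\alpha(a)=1$, and the unit arc $(\ell,a)\to t$ if $\alpha(a)=0$. The query for $x$ consists of $s$, all $\tau^+_{i,x_i}$, and all $\tau^-_{i,b}$ with $b\ne x_i$.

If $b\ne x_{i_j}$, then setting $y_A=1$ and $y_B=0$ cuts none of the five arcs. If $b=x_{i_j}$, then the choices $(y_A,y_B)=(0,0),(1,1),(0,1),(1,0)$ cost
\[
1+y_u,\qquad 2-y_w,\qquad 2+y_u-y_w,\qquad 2,
\]
respectively. The minimum is $1+y_u(1-y_w)$, which is $1$ plus the cost of an arc $u\to w$.

So the minimum cut is $\ell W$ plus the minimum cut of a graph made of $W$ disjoint directed paths, one for each trajectory. Such a path leads from $s$ to $t$ exactly when $\alpha(a_0)=1$ and $\alpha(a_\ell)=0$. The minimum cut is therefore $(2m+\frac12f(x))W$. The family is $(q^m,\frac1{20m})$-hard, and Lemma~\ref{lem:hard} applies.
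\end{proof}

\subsection{Lower Bound for Sparsifiers Obtained by Contraction}

A \emph{contraction} of $G$ is obtained by partitioning $V$ into classes, with the terminals in different classes, and merging each class into one vertex. The upper bound $2^{2^k}$ of \cite{HKNR} is of this kind.

\begin{theorem}\label{thm:contract}
Let $k$, $\eps$ and $m$ be as in Theorem~\ref{thm:basic}. There is a graph with $k$ terminals for which every contraction that is a $(1+\eps)$-cut-sparsifier has at least $2^{2^{m-2}-1}$ vertices.
\end{theorem}

\begin{proof}
Take the graph $G_f$ of \eqref{eq:basic} with $f\equiv0$, and suppose the contraction has $v$ vertices. For each $x$, a minimum cut of the contraction for $S_x$ gives a cut $y^x$ of $G_f$ that is constant on classes. Its capacity is at most $(1+\eps)6mW\le6mW+W/5$.

On input $x$, the trajectory that is at table $r$ after $m$ steps has initial and final label $r(x)$. If $y^x_{(m,r)}\ne r(x)$, then its term in \eqref{eq:cut} is at least $2$. So for each $x$ this happens for at most $W/10$ tables $r$.

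Each class $K$ defines a table $g_K$ by $g_K(x)=y^x_K$. On average over $r$, the table $r$ differs from the table of the class containing $(m,r)$ in at most a tenth of its $N=2^m$ entries. By Markov's inequality, at least half of all $2^N$ tables are within Hamming distance $N/5$ of one of the $v$ tables $g_K$. The binary entropy of $1/5$ is less than $3/4$, so a ball of this radius contains at most $2^{3N/4}$ tables. Hence $v\ge2^{N/4-1}$.
\end{proof}

\subsection{Nearly Tight Bounds for Additive Error}

In the graphs of \eqref{eq:basic}, the queried cuts are a constant fraction of the total capacity. For such cuts an exponential dependence on $1/\eps$ is also sufficient. The sketch records the part of an iterative algorithm that a few random edges depend on, as in constant-time algorithms for linear programs \cite{Yos}.

\begin{theorem}\label{thm:additive}
Let $\eps\le1/45$. Consider sketches of undirected graphs with $k\ge4$ terminals and known total capacity $C$ that estimate any fixed $\mc_G(S)$ to within $\pm\eps C$ with probability at least $2/3$. Such a sketch needs $2^{\Omega(\min\{k,1/\eps\})}$ bits, and there is one with $2^{O(\eps^{-1}\log(1/\eps))}\log k$ bits.
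\end{theorem}

\begin{proof}
The graphs of \eqref{eq:basic} have $C\le22mW$. If $\eps\le1/(45m)$, the error is below $W/2$ and the estimate determines $f(x)$. The lower bound follows from Lemma~\ref{lem:index}.

For the upper bound, scale so that $C=1$, discard isolated vertices, and let $d_v$ be the weighted degree of $v$. Orient each edge $e$ arbitrarily, with ends $e^+$ and $e^-$. Fix $S$, and let $Y$ be the set of $y\in[0,1]^V$ that equal $1$ on $S$ and $0$ on $T\setminus S$. Put
\[
\Phi(y)=\sum_ec_e|y_{e^+}-y_{e^-}|,\qquad B(y,z)=\sum_ec_ez_e(y_{e^+}-y_{e^-}).
\]
Rounding $y$ at a random threshold shows that $\mc_G(S)=\min_{y\in Y}\Phi(y)$.

Give pairs $(y,z)$ the Euclidean norm $\|(y,z)\|^2=\sum_vd_vy_v^2+\sum_ec_ez_e^2$. The set $K=Y\times[-1,1]^E$ lies in the ball of radius $\sqrt3$, and the projection $\Pi$ onto $K$ acts on each coordinate separately. Define a linear map $M$ by
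\[
M(y,z)_v=\sum_{e\ni v}\frac{c_e}{d_v}(\pm z_e),\qquad M(y,z)_e=y_{e^-}-y_{e^+},
\]
where the sign is $+$ if $v=e^+$. Then $\ip{M(y,z)}{(y',z')}=B(y',z)-B(y,z')$, and $\|M\|\le\sqrt2$ by Cauchy--Schwarz.

Let $\hat M$ be the estimate of $M$ that replaces the average at each vertex $v$ by the average over $b$ independent edges, drawn with probabilities $c_e/d_v$. We draw new edges each time $\hat M$ is applied. Thus $\E\|\hat M\zeta-M\zeta\|^2\le2/b$ for $\zeta\in K$. Starting from $\zeta_1=\Pi(0)$, run $R$ rounds of the extragradient method \cite{Nem}:
\[
w_j=\Pi\big(\zeta_j-\tfrac12\hat M\zeta_j\big),\qquad \zeta_{j+1}=\Pi\big(\zeta_j-\tfrac12\hat Mw_j\big).
\]

Let $w,\zeta'$ be what round $j$ would produce from $\zeta=\zeta_j$ if it used $M$ itself. For every $u\in K$, the optimality conditions of the two projections give
\begin{align*}
\ip{Mw}{\zeta'-u}&\le\|\zeta-u\|^2-\|\zeta'-u\|^2-\|\zeta-\zeta'\|^2,\\
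\ip{M\zeta}{w-\zeta'}&\le\|\zeta-\zeta'\|^2-\|w-\zeta'\|^2-\|\zeta-w\|^2 .
\end{align*}
Also $\ip{M(w-\zeta)}{w-\zeta'}\le\|\zeta-w\|^2+\|w-\zeta'\|^2$. Adding the three inequalities and using $\ip{Mw}{w}=0$, we get
\[
-\ip{Mw}{u}\le\|\zeta-u\|^2-\|\zeta'-u\|^2 .
\]
Let $\nu_j$ be the sum of the norms of the two sampling errors in round $j$. Since $\Pi$ is nonexpansive, $\|w_j-w\|\le\nu_j$ and $\|\zeta_{j+1}-\zeta'\|\le\nu_j$. As $K$ is bounded, it follows that for all $u\in K$,
\[
-\ip{Mw_j}{u}\le\|\zeta_j-u\|^2-\|\zeta_{j+1}-u\|^2+O(\nu_j).
\]

Average this over $j$, and let $(\bar y,\bar z)$ be the average of the $w_j$. Take $u=(y^*,z^*)$, where $y^*$ minimizes $\Phi$ over $Y$ and $z^*_e$ is the sign of $\bar y_{e^+}-\bar y_{e^-}$. Then
\[
0\le\Phi(\bar y)-\mc_G(S)\le B(\bar y,z^*)-B(y^*,\bar z)=O\Big(\frac1R+\frac1R\sum_j\nu_j\Big).
\]
The right side has expectation $O(1/R+1/\sqrt b)$. With $R=O(1/\eps)$ and $b=O(1/\eps^2)$, it is at most $\eps/2$ with probability $0.9$. Now draw $O(1/\eps^2)$ further edges with probabilities $c_e$. By Chebyshev's inequality, the mean of $|\bar y_{e^+}-\bar y_{e^-}|$ over these edges is within $\eps/2$ of $\Phi(\bar y)$ with probability $0.9$. This mean is our estimate.

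None of the random choices depends on $S$. Every coordinate of an iterate is computed from at most $b+2$ earlier coordinates, by a rule that involves no capacities. So the estimate unrolls into a formula with $\poly(1/\eps)\cdot(b+2)^{2R}$ nodes. A node is described by its type, a sign, and the name of its terminal if it belongs to one, which takes $O(\log k)$ bits. The sketch is this formula.
\end{proof}

\end{document}
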